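\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\Z}{{\bf Z}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\F}{{\bf F}}
\newcommand{\PP}{{\bf P}}
\newcommand{\A}{{\bf A}}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\cores}{cor}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\title{Good reduction of a $p$-adic curve is not determined by its
geometrically pro-$p$ fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $X$ be a smooth, proper, geometrically connected curve of genus $g \ge 2$
over a finite extension $L$ of $\Q_p$. Its geometrically pro-$p$ fundamental
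group $\Pi_X$ is the quotient of $\pi_1(X)$ which fits in an exact sequence
\[ 1 \to \Delta_X \to \Pi_X \to G_L \to 1, \]
where $\Delta_X$ is the maximal pro-$p$ quotient of $\pi_1(X_{\bar L})$ and
$G_L = \Gal(\bar L/L)$. We consider the question of whether $\Pi_X$, as an
abstract profinite group, determines if $X$ has good reduction. We shall show
that it does not, for any prime $p$.

The neighboring questions have positive answers. Oda \cite{oda} characterized
good reduction by the outer action of inertia on the pro-$\ell$ fundamental
group for $\ell \neq p$, and Andreatta, Iovita and Kim \cite{aik} gave a
crystalline analogue for $\ell = p$. By a theorem of Mochizuki \cite{mo-rel},
the group $\Pi_X$ together with its map to $G_L$ determines $X$ itself. In
these results, the field $L$ is part of the data. In the absolute setting, in
which only the group is given, Mochizuki \cite{mo-abs} recovered the special
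fiber of the stable model from the full group $\pi_1(X)$. Mochizuki and
Tsujimura \cite{mt} have since recovered the curve from its geometrically
pro-$\Sigma$ fundamental group, for any set $\Sigma$ which contains $p$ and at
least one other prime.

For the group $\Pi_X$ alone, the closest earlier work is that of Hoshi
\cite{hoshi}. He reconstructs from $\Pi_X$ several invariants of the stable
model, and he obtains a group-theoretic criterion for good reduction under the
hypothesis that $X$ is ordinary. This leaves open the case of nonordinary
curves. Our main result is that no such criterion exists in general.
Throughout, we set $q = p$ if $p$ is odd and $q = 4$ if $p = 2$.

\begin{theorem} \label{main}
Let $p$ be a prime. Let $m = kq-1$ for an integer $k \ge 2$, or let $m = 3$
and $p \ge 5$. Set $g = (p-1)(m-1)/2$. There exist a finite extension $L$ of
$\Q_p$ and smooth, proper, geometrically connected curves $X$ and $X'$ of
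genus $g$ over $L$ such that:
\begin{enumerate}
\item[a.] The profinite groups $\Pi_X$ and $\Pi_{X'}$ are isomorphic.
\item[b.] The curve $X$ has good reduction over $L$.
\item[c.] The curve $X'$ does not have good reduction over any finite
extension of $L$. Its stable reduction has $m-1$ components of positive genus
if $p$ is odd, and $(m-1)/2$ if $p = 2$.
\end{enumerate}
With $L$ and the group fixed, each of $X$ and $X'$ can be chosen in
uncountably many isomorphism classes over $\bar L$.
\end{theorem}

As $X$ and $X'$ are not isomorphic, they also contradict the absolute pro-$p$
form of Grothendieck's anabelian conjecture, for which we refer to Tsujimura
\cite{tsu}. The Jacobians of both curves have potentially good reduction, so
one might still hope to recover the isogeny class of that reduction. However,
not even its Newton polygon can be recovered.

\begin{theorem} \label{newton}
Let $p$ be a prime and $r \ge 3$. For $m = p^r-1$, the curves of Theorem
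\ref{main} can be chosen so that the reduction of the Jacobian of $X$ has
$1/(r(p-1))$ as a slope, while the Jacobian of $X'$ has potentially good
supersingular reduction.
\end{theorem}

Our curves are fibers of a single family of cyclic covers of $\PP^1$ of degree
$p$, with base $B$ an open subset of $\PP^1$. We find points of $B(L)$, with
different reduction of the fiber, for which $G_L$ surjects onto the maximal
pro-$p$ quotient of $\pi_1(B)$ and at which all Brauer classes of $B$ take the
same values. The following result then shows that these surjections differ by
automorphisms of $G_L$. Let $\tau \colon G_L \to T$ be the quotient by wild
inertia, let $\mu$ be the group of $p$-power roots of unity in $\bar L$, and
let $\chi \colon G_L \to \Aut(\mu)$ be the cyclotomic character. We write
$\inv$ for the invariant map $H^2(G_L,\mu) \to \Q/\Z$.

\begin{theorem} \label{lift}
Let $L$ be a finite extension of $\Q_p(\mu_q)$, and let $\psi$ and $\psi'$ be
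surjections of $G_L$ onto a profinite group $Q$. Suppose that there is a
homomorphism $Q \to T \times \Aut(\mu)$ whose composite with each of $\psi$
and $\psi'$ is $(\tau,\chi)$, and that
\[ \inv(\psi^*c) = \inv(\psi'^*c) \]
for all $c \in H^2(Q,\mu)$. Then $\psi' = \psi \circ \alpha$ for an
automorphism $\alpha$ of $G_L$.
\end{theorem}

Here and below, homomorphisms and cochains are continuous. Isomorphisms of
local Galois groups which do not come from the fields have been known since
the work of Jarden and Ritter \cite{jr} and of Jannsen and Wingberg \cite{jw}.
Theorem \ref{lift} is an analogue of the classification, in large genus, of
surjections of a surface group onto a finite group by the image of the
fundamental class \cite{liv,dt}. We prove it by counting homomorphisms, a
method which goes back to Lov\'asz \cite{lov}. The counts are weighted by a
cohomology class, as in Dijkgraaf--Witten theory and in the work of Sawin and
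Wood on $3$-manifold groups \cite{sw}. Unweighted counts of homomorphisms from
$G_L$ to $p$-groups were made by Yamagishi \cite{yam} (see also \cite{bg}).
We also note that Hoshi has used the abundance of homomorphisms from Galois
groups to pro-$p$ groups to construct nongeometric pro-$p$ sections
\cite{hoshi-sec}.

\section{Construction of the curves} \label{constr}

Fix $p$, $m$ and $g$ as in Theorem \ref{main}. Note that $m(m-1)$ is prime to
$p$ if $p$ is odd, and that $m \equiv 3 \bmod 4$ and $m \ge 7$ if $p = 2$.
Let $\bar\Z_p$ be the ring of integers of $\bar\Q_p$. A bar over an element
will denote its reduction. Consider a polynomial
\[ f = \prod_{i=1}^m (1-t/t_i)^{n_i} \]
of degree $n = \sum n_i$, with $t_i \in \bar\Z_p^\times$. We call $f$
{\em admissible} if the following conditions hold.
\begin{enumerate}
\item[(i)] The integers $n_1,\dots,n_m$ and $n$ are prime to $p$.
\item[(ii)] There are $f_0 \in \bar\Z_p[t]$ with $f_0(0) = 1$ and
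$u_0 \in \bar\Z_p^\times$ such that
\[ f/f_0^p \equiv 1 + u_0t^m \bmod t^{m+1}. \]
\item[(iii)] The space of $(c_i) \in \F_p^m$ with $\sum c_i \bar t_i = 0$ is
spanned by one vector, and this vector has $\sum c_i \neq 0$.
\end{enumerate}
Condition (iii) implies that the $\bar t_i$ are distinct.

\begin{lemma} \label{adm}
An admissible polynomial exists.
\end{lemma}

\begin{proof}
Suppose first that $m = 3$ and $p \ge 5$. The conic $x^2+y^2 = 1$ has at most
$p+1 < 2p-2$ points over $\F_p$, so $1-x^2$ is a nonsquare for some
$x \in \F_p$. Hence there is a positive integer $c$ such that $-c(c+2)$ is a
nonsquare modulo $p$. Then $c(c+1)(c+2)$ is prime to $p$. Set
\[ f = (1-t)^c\Bigl(1+ct+\frac{c(c+1)}{2}t^2\Bigr)
     \equiv 1 - \binom{c+2}{3}t^3 \bmod t^4. \]
Conditions (i) and (ii) hold with $f_0 = 1$. The quadratic factor has
discriminant $-c(c+2)$, so its roots $t_1$ and $t_2$ reduce to elements of
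$\F_{p^2} \setminus \F_p$. With $t_3 = 1$, the space in (iii) is therefore a
line. It contains $(c+1,c+1,2)$, so (iii) holds.

Now let $m = kq-1$, so that $p$ divides $m+1$ and $p < m-1$. Let $\mathcal G$
be the Galois group of the irreducible separable polynomial $t^m+t^p+\beta$
over $\bar\F_p(\beta)$. Let $V \subseteq \F_p^m$ be the $\mathcal G$-module of
linear relations among its roots. The roots have sum zero, so $V$ contains the
constant vectors. We claim that it contains no others.

The splitting field is unramified outside $\beta = 0,\infty$ and is tame at
$\infty$. Hence $\mathcal G$ is generated by the conjugates of an inertia
group $I$ at $0$. Over $\bar\F_p((\beta))$, the polynomial is the product of
$m-p$ linear factors and an Eisenstein factor of degree $p$. Let $C$ be the
set of roots of the latter. The group $I$ fixes the roots outside $C$ and
contains a $p$-cycle $\sigma$ on $C$. For $t \in C$, the different of
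$\bar\F_p((t))$ over $\bar\F_p((\beta))$ is generated by $t^{m-1}$. Thus
\[ \Tr\bigl(t^i\bar\F_p[[t]]\bigr)
   = \beta^{\lfloor (i+m-1)/p \rfloor}\bar\F_p[[\beta]] \]
for all $i$ \cite[III, \S3]{serre}. These ideals differ for $i = 1$ and
$i = 2$, so $\Tr(t) \neq 0$. That is, the characteristic function of $C$ is
not in $V$.

If an element of $V$ were nonconstant on $C$, then by applying $\sigma-1$
repeatedly we would obtain a nonzero multiple of this characteristic function.
Therefore $I$ acts trivially on $V$, and hence so does $\mathcal G$. As
$\mathcal G$ is transitive on the roots, the claim follows.

Since $\F_p^m$ is finite, we can specialize $\beta$ to a nonzero element of
$\bar\F_p$ without introducing a new relation. Rescaling the roots, we obtain
a polynomial $t^m+\bar a^pt^p+1$, with $a \in \bar\Z_p$, whose roots satisfy
only the constant relations. Then $f = t^m+(1+at)^p$ is admissible, with all
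$n_i = 1$ and $f_0 = 1+at$.
\end{proof}

We fix an admissible $f$. By (iii), there are integers $k_i$ with
$\sum k_i = n$ and $\sum k_i\bar t_i = 0$. Fix a prime $d > \max(m,p)$, and
set $\eta = \zeta_p-1$. Let $K$ be a finite extension of $\Q_p$ containing
$\mu_q$, $\mu_d$, the $t_i$ and the coefficients of $f_0$. Let $\varpi$ be a
uniformizer of $K$, and let $v$ be the valuation on $\bar K$ with
$v(\varpi) = 1$. Enlarging $K$, we may assume that
\[ b = v(\eta^p) \]
is divisible by $2m$. Note that $b$ is also divisible by $p$.

Let $B = \PP^1_K \setminus \{1/t_1,\dots,1/t_m\}$, with coordinate $\lambda$,
and set
\begin{equation} \label{family}
  F(t,\lambda) = f(t)(1-\lambda t)^{-n}\kappa(\lambda), \qquad
  \kappa(\lambda) = \prod_{i=1}^m (1-\lambda t_i)^{k_i}.
\end{equation}
The divisor of $F$ on $\PP^1 \times B$ is supported on the $m+1$ disjoint
sections $t = t_i$ and $t = 1/\lambda$, with multiplicities $n_i$ and $-n$.
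Therefore, the normalization of $\PP^1 \times B$ in the extension $y^p = F$ is
a smooth proper family of geometrically connected curves of genus $g$ over
$B$. We denote its fiber at $\lambda$ by $X_\lambda$.

Let $\Delta$ be the pro-$p$ fundamental group of a geometric fiber. The
homotopy sequence of the family gives an extension of $\pi_1(B)$ by $\Delta$
\cite[Proposition 2.7]{stix}, and hence a homomorphism
$\omega \colon \pi_1(B) \to \Out(\Delta)$. Let $P$ denote the maximal pro-$p$
quotient of the arithmetic fundamental group $\pi_1(B)$.

\begin{lemma} \label{monod}
The homomorphism $\omega$ factors through $P$.
\end{lemma}

\begin{proof}
Let $J$ be the Jacobian of the geometric fiber. The Frattini quotient of
$\Delta$ is $J[p]$, and the kernel of $\Out(\Delta) \to \Aut(J[p])$ is
pro-$p$. So it suffices to show that $\pi_1(B)$ acts unipotently on $J[p]$.

Let $\sigma$ be the automorphism $y \mapsto \zeta_py$. If $\sigma D - D$ is
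the divisor of a function, then that function can be scaled to have norm $1$.
By Hilbert's Theorem 90, every $\sigma$-invariant divisor class therefore
contains an invariant divisor. It follows that the fixed group of $\sigma$ on
$J$ is generated by differences of ramification points. These points are
sections over $B$, so $\pi_1(B)$ acts trivially on the kernel of $\sigma-1$ in
$J[p]$. Now $\sigma-1$ is nilpotent on $J[p]$ and commutes with $\pi_1(B)$.
Each quotient $\ker(\sigma-1)^{i+1}/\ker(\sigma-1)^i$ embeds in
$\ker(\sigma-1)$, and the lemma follows.
\end{proof}

We now choose the points of $B$. Let $L$ be the unramified extension of $K$ of
degree $d$, and set
\[ A(\lambda) = \prod_{i=1}^m (1-\lambda t_i). \]
Let $j \ge 1$, and let $u$ be a unit of $K$ such that $\bar u$ is not a $d$th
power in the residue field of $K$. Consider the equation
\begin{equation} \label{points}
  \lambda^d = u\varpi^{dj}A(\lambda).
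\end{equation}
In terms of $x = \lambda/\varpi^j$, it is a monic equation of degree $d$ whose
reduction $x^d = \bar u$ is irreducible. Hence any root $\lambda$ generates
$L$ over $K$ and satisfies
\begin{equation} \label{val}
  v(\lambda) = v(\phi\lambda-\lambda) = j,
\end{equation}
where $\phi$ generates $\Gal(L/K)$. Let $\Lambda_j \subset B(L)$ be the
uncountable set of roots obtained as $u$ varies, and set
$\Lambda = \Lambda_1 \cup \Lambda_{b-1}$. Each $\lambda \in \Lambda$ gives a
homomorphism $\lambda_* \colon G_L \to P$, well-defined up to conjugacy. Since
$\mu_p \subset K$, the action of $\pi_1(B)$ on $\mu$ factors through $P$.

\begin{prop} \label{full}
For each $\lambda \in \Lambda$, the homomorphism $\lambda_*$ is surjective.
For each $c \in H^2(P,\mu)$, the invariant of the pullback of $c$ by
$\lambda_*$ is independent of $\lambda \in \Lambda$.
\end{prop}

\begin{proof}
For the first statement, we must show that
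$H^1(P,\mu_p) \to H^1(G_L,\mu_p)$ is injective. By Kummer theory, this is the
map on units modulo $p$th powers given by evaluation at $\lambda$. Suppose,
then, that $aw \in L^{\times p}$, where $a \in K^\times$ and
\[ w = \prod (1-\lambda t_i)^{c_i}, \qquad \sum c_i = 0. \]
Then $\phi(w)/w$ is a $p$th power. If some $c_i$ is prime to $p$, then
$\sum c_it_i$ is a unit by (iii). For $\lambda \in \Lambda_j$, we have
\[ \phi(w)/w \equiv 1 - (\phi\lambda-\lambda)\sum c_it_i
   \bmod \varpi^{j+1}, \]
so $v(\phi(w)/w-1) = j$ by (\ref{val}). But if $x$ is a principal unit of $L$,
then $v(x^p-1)$ is either divisible by $p$ or at least $b$. Neither is true of
$j = 1$ or $j = b-1$. Hence all $c_i$ are divisible by $p$. Then
$a \in L^{\times p}$, and so $a \in K^{\times p}$, as $d$ is prime to $p$.

For the second statement, let $\beta \in \Br(B)$ be the image of $c$. We must
show that $\inv_L \beta(\lambda)$ is constant on $\Lambda$. The function
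$h = \lambda^d/A(\lambda)$ defines a finite flat morphism
$B \setminus \{\infty\} \to \A^1_K$ of degree $d$. By (\ref{points}), each
$\lambda \in \Lambda$ identifies ${\rm Spec}\,L$ with the fiber of $h$ over a
point $a \in \A^1(K)$. Corestriction of Brauer groups along a finite flat
morphism commutes with base change \cite[\S3.8]{cts}, so
\[ \inv_L \beta(\lambda) = \inv_K \cores_{L/K}\beta(\lambda)
   = \inv_K\bigl((\cores_h\beta)(a)\bigr). \]
As $\Br(\A^1_K) = \Br(K)$ \cite[\S6.1]{cts}, this is independent of $a$.
\end{proof}

It remains to find the reduction of the curves $X_\lambda$. The method is the
usual one for cyclic covers of degree $p$ \cite{lehr,mat}, and we give the
details that we need.

Let $X$ be a curve $y^p = F(t)$ of genus $g$ over a finite extension $L'$ of
$K$. Consider a closed disc $v(t-a) \ge v(r)$, with $a \in L'$ and
$r \in L'^\times$, and with coordinate $w = (t-a)/r$. Suppose that
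\begin{equation} \label{as}
  F = H^p(1+\eta^pF_1)
\end{equation}
with $H, F_1 \in L'(w)$, where $F_1$ is integral for the Gauss valuation in
$w$ and reduces to a polynomial of degree $e \ge 2$ prime to $p$. We then say
that the disc {\em carries} the smooth projective curve $z^p-z = \bar F_1(w)$.
This curve is geometrically connected of genus $(p-1)(e-1)/2 > 0$.

\begin{lemma} \label{discs}
Suppose that $s$ distinct discs carry curves $C_1,\dots,C_s$ whose genera have
sum $g$. Then:
\begin{enumerate}
\item[a.] The $C_i$ are the components of positive genus of the stable
reduction of $X$. The Jacobian of $X$ has potentially good reduction, and its
reduction over $\bar\F_p$ is the product of the Jacobians of the $C_i$.
\item[b.] If $s = 1$, then $X$ has good reduction over $L'$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (\ref{as}), set $y = H(1+\eta z)$. The polynomial
$((1+\eta z)^p-1)/\eta^p$ is integral and reduces to $z^p-z$. Hence the Gauss
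valuation of the $i$th disc extends to a valuation $v_i$ of $L'(X)$ whose
residue field is the function field of $C_i$. The same holds over any finite
extension of $L'$.

On any regular proper model of $X$, the valuation $v_i$ is that of a component
of the special fiber. For otherwise it would be the valuation of an
exceptional curve in a sequence of blow-ups of closed points
\cite[Theorem 8.3.26]{liu}, and $C_i$ would have genus $0$. We apply this to a
regular semistable model over a finite extension. The genus $g$ is the sum of
the geometric genera of the components and the first Betti number of the dual
graph. So the dual graph is a tree, and all components other than the $C_i$
are rational. This proves (a).

For (b), take the minimal regular model over $L'$, with canonical divisor
$\mathcal K$. Let $D$ be the component given by $v_1$, and let $e$ be its
multiplicity. As $\mathcal K$ has nonnegative degree on every component of the
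special fiber, adjunction gives
\[ 2g-2 \ge e\,\mathcal K \cdot D = e(2p_a(D)-2-D^2). \]
Here $p_a(D) \ge g$ and $D^2 \le 0$. Thus $e = 1$, $p_a(D) = g$ and $D^2 = 0$.
Therefore $D$ is the entire special fiber and is smooth.
\end{proof}

\begin{prop} \label{red}
Let $\lambda \in \Lambda$.
\begin{enumerate}
\item[a.] If $\lambda \in \Lambda_{b-1}$, then $X_\lambda$ has good reduction
over $L$. Its reduction over $\bar\F_p$ is the curve $z^p-z = w^m$.
\item[b.] If $\lambda \in \Lambda_1$, then the components of positive genus of
the stable reduction of $X_\lambda$ are $m-1$ copies of $z^p-z = w^2$ if $p$
is odd, and $(m-1)/2$ copies of $z^2-z = w^3$ if $p = 2$.
\end{enumerate}
In both cases, the Jacobian of $X_\lambda$ has potentially good reduction,
given by the product of the Jacobians of these curves.
\end{prop}

\begin{proof}
Suppose that $v(\lambda) = b-1$. Choose $r \in K$ with $v(r) = b/m \ge 2$, and
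set $t = rw$. We consider the three factors in (\ref{family}), ignoring terms
of Gauss valuation greater than $b$. By (ii), the function $f/f_0^p$ becomes
$1+u_0r^mw^m$. The factor $(1-\lambda t)^{-n}$ becomes $1$, since
$v(\lambda r) > b$. Finally, we have
\[ \kappa(\lambda) \equiv 1-\lambda\sum k_it_i \bmod \lambda^2, \]
and $v(\sum k_it_i) \ge 1$, so $v(\kappa(\lambda)-1) \ge b$. Thus (\ref{as})
holds over $L$ with $H = f_0$ and $\bar F_1 = c_1w^m+c_0$, where $c_1 \neq 0$.
The resulting curve has genus $g$, so Lemma \ref{discs} applies.

Now suppose that $v(\lambda) = 1$. We may work over a sufficiently large
finite extension of $L$. Choose $r$ with $u_0r^{m-1} = n\lambda$, and set
$t = rx$ and $\gamma = u_0r^m$. Then $0 < v(\gamma) = m/(m-1) < b$, and
\[ \Psi(x) = \frac{F}{\kappa(\lambda)f_0^p}
   = (1+u_0t^m+\cdots)(1+n\lambda t+\cdots) = 1+\gamma\Phi(x). \]
Here $\Phi$ is a power series whose coefficients are integral and tend to $0$,
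and $\bar\Phi = x^m+x$. Let $\Phi_i$ be its $i$th derivative divided by $i!$.

Let $p$ be odd. Then $\bar\Phi_1 = mx^{m-1}+1$ has $m-1$ simple roots. Each
lifts to a zero $s$ of $\Phi_1$, and $\Phi_2(s)$ is a unit. Choose $\theta$
with $v(\gamma\theta^2) = b$, so that $v(\theta) > 0$. Then
\[ \Psi(s+\theta w)/\Psi(s)
   = 1 + \frac{\gamma\theta^2\Phi_2(s)}{\Psi(s)}w^2 + \cdots, \]
where the omitted terms have valuation greater than $b$. Hence the disc
$v(x-s) \ge v(\theta)$ carries a curve $z^p-z = cw^2$ with $c \neq 0$. These
$m-1$ discs are disjoint, and the genera have sum $g$.

Let $p = 2$, so that $b = v(4)$. Since $m \equiv 3 \bmod 4$, the polynomial
$\bar\Phi_1 = (x^{(m-1)/2}+1)^2$ has $(m-1)/2$ distinct roots, and
$\bar\Phi_3 = x^{m-3}$ vanishes at none of them. The series
\[ \Phi_1^2 - (4/\gamma)\Phi_2\Psi \]
reduces to $\bar\Phi_1^2$. By Weierstrass preparation, it has a zero $s$ above
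each of these roots. Set $\gamma' = \gamma/\Psi(s)$ and
$a = \gamma'\Phi_1(s)/2$. Then $a^2 = \gamma'\Phi_2(s)$, and in particular
$v(a) > 0$. Choosing $\theta$ with $v(\gamma\theta^3) = b$, we have
\[ \Psi(s+\theta w)/\Psi(s)
   = (1+a\theta w)^2 + \gamma'\theta^3\Phi_3(s)w^3 + \cdots, \]
where again the omitted terms have valuation greater than $b$. We obtain
$(m-1)/2 = g$ disjoint discs, each carrying a curve $z^2-z = cw^3$ of genus
$1$. For either parity of $p$, Lemma \ref{discs} now applies.
\end{proof}

\section{Proofs of the main results}

We begin with Theorem \ref{lift}. Assume its hypotheses, and set $G = G_L$. We
shall use that $G$ is topologically finitely generated
\cite[Theorem 7.4.1]{nsw}. We shall also use Tate duality
\cite[Theorem 7.2.6]{nsw}: for a finite $G$-module $M$ of $p$-power order, with
dual $M^\vee = \Hom(M,\mu)$, the cup product and $\inv$ give a perfect pairing
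of $H^i(G,M)$ with $H^{2-i}(G,M^\vee)$.

By a {\em cover}, we mean a surjection of profinite groups $E \to Q$ whose
kernel is a finite $p$-group. We let $E$ act on $\mu$ through $Q$. It acts
trivially on $\mu_q$, and the kernel of $E \to T$ is pro-$p$. The map $\psi$
has only finitely many lifts $\rho \colon G \to E$. For $c \in H^2(E,\mu)$,
set
\[ \langle\rho,c\rangle = \exp(2\pi i\inv(\rho^*c)), \qquad
   Z_\psi(E,c) = \sum_\rho \langle\rho,c\rangle, \]
the sum being over these lifts. We define $Z_{\psi'}(E,c)$ in the same way.

\begin{lemma} \label{sums}
For every cover $E$ and every $c \in H^2(E,\mu)$, we have
$Z_\psi(E,c) = Z_{\psi'}(E,c)$.
\end{lemma}

\begin{proof}
We use induction on the order of the kernel of $E \to Q$. If the kernel is
trivial, the statement is the hypothesis on invariants. Otherwise, let $M$ be
a minimal nontrivial normal subgroup of $E$ contained in it. Let $W$ be the
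kernel of $E \to T$. Since $W$ is pro-$p$, it centralizes a nontrivial element
of $M$, and hence all of $M$ by minimality. So $M$ is an irreducible
$\F_p[T]$-module. In particular, every lift of $\psi$ or $\psi'$ gives $M$ the
same $G$-module structure. Let $Z^1$ be the finite group of $1$-cocycles
$G \to M$. It acts freely on the lifts of $\psi$ by
$(z\rho)(\sigma) = z(\sigma)\rho(\sigma)$, and two lifts are in the same orbit
exactly when they agree modulo $M$.

Let $\tilde E$ be the extension of $E$ by $\mu$ with class $c$, and let
$\tilde M$ be the inverse image of $M$. It is a central extension of $M$ by
$\mu$. The radical of its commutator pairing $M \times M \to \mu_p$ is normal
in $E$, so the pairing is either trivial or nondegenerate.

Suppose first that it is trivial. Then
\begin{equation} \label{ext}
  1 \to \mu \to \tilde M \to M \to 1
\end{equation}
is an exact sequence of $E/M$-modules. For a lift $\rho$, let
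$\delta_\rho \colon H^1(G,M) \to H^2(G,\mu)$ be its connecting map. Lifting
$z$ and $\rho$ to continuous maps into $\tilde M$ and $\tilde E$ and
multiplying, we see that
\[ (z\rho)^*c = \rho^*c + \delta_\rho(z). \]
Hence the orbit of $\rho$ contributes zero to $Z_\psi(E,c)$ unless
$\delta_\rho = 0$.

Let $R$ be the set of homomorphisms $\tilde M \to \mu$ which are the identity
on $\mu$. As $\mu$ is divisible, $R$ is a torsor under $M^\vee$, and $E/M$ acts
on it. Up to sign, $\delta_\rho$ is the cup product with the class of this
torsor in $H^1(G,M^\vee)$. By duality, $\delta_\rho = 0$ if and only if
$\rho(G)$ has a fixed point on $R$. In that case, the number of fixed points
is $N = \#H^0(G,M^\vee)$. Writing $E_r$ for the stabilizer of $r \in R$, we
obtain
\begin{equation} \label{first}
  Z_\psi(E,c) = \frac1N \sum_r Z_\psi(E_r,c|_{E_r}).
\end{equation}
Here $r$ runs over the elements of $R$ for which $E_r$ surjects onto $Q$, as
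no other stabilizer contains the image of a lift.

For such an $r$, the kernel of $r$ is normal in the inverse image
$\tilde E_r$ of $E_r$, and it maps isomorphically onto $M$. The quotient
$\tilde E_r/\ker r$ defines a class $c_r \in H^2(E_r/M,\mu)$ which inflates to
$c|_{E_r}$. Let $o_r \in H^2(E_r/M,M)$ be the class of the extension $E_r$. A
lift $\bar\rho$ of $\psi$ to $E_r/M$ has $\#Z^1$ lifts to $E_r$ if
$\bar\rho^*o_r = 0$, and none otherwise. The group $E$ acts on $M^\vee$
through $T$, so each $\xi \in H^0(G,M^\vee)$ is an $E$-equivariant map
$M \to \mu$. By duality, the average of $\langle\bar\rho,\xi_*o_r\rangle$ over
all such $\xi$ is $1$ if $\bar\rho^*o_r = 0$, and $0$ otherwise. Thus
(\ref{first}) becomes
\[ Z_\psi(E,c) = \frac{\#Z^1}{N^2} \sum_r \sum_\xi
   Z_\psi(E_r/M,\,c_r+\xi_*o_r). \]
The same formula holds for $\psi'$, with the same covers, classes and
coefficients. Each cover $E_r/M$ has smaller kernel than $E$, so we may
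conclude by induction.

Now suppose that the pairing is nondegenerate. The commutators in $\tilde M$
are central of order dividing $p$, and $p$ divides $\binom q2$. So
$x \mapsto x^q$ is a homomorphism $\tilde M \to \mu$. It maps $\mu$ onto
itself, and therefore its kernel $Y$ is an extension of $M$ by $\mu_q$. The
group $Y$ is normal in $\tilde E$, and conjugation gives an action of $E$ on
it. The subgroup $W$ acts trivially on $\mu_q$ and on $M$, and hence acts
through a homomorphism $W \to \Hom(M,\mu_q)$. By nondegeneracy, this
homomorphism is bijective on $M$. Its kernel $W'$ is normal in $E$, and
$W = M \times W'$. Setting $E_1 = E/W'$ and $E_2 = E/M$, we have
\[ E = E_1 \times_T E_2. \]

The group $E_1$ is an extension of $T$ by $M$, and it acts on $Y$. A Sylow
$p$-subgroup of $T$ is isomorphic to $\Z_p$, so the extension splits. Fix a
splitting. Then $\tilde E_1 = Y \rtimes T$ is an extension of $E_1$ by
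$\mu_q$, and conjugation in $\tilde E_1$ induces the given action of $E_1$ on
$Y$. Let $c_1 \in H^2(E_1,\mu_q)$ be its class. The diagonal copy of $Y$ is
normal in $\tilde E \times_{E_1} \tilde E_1$. The quotient by it is an
extension of $E_2$ by $(\mu\times\mu_q)/\mu_q \cong \mu$, whose class $c_2$
inflates to $c-c_1$ on $E$.

A lift of $\psi$ to $E$ is a pair consisting of a lift $\rho_1$ of $\tau$ to
$E_1$ and a lift of $\psi$ to $E_2$. Consequently,
\[ Z_\psi(E,c) = Z_\psi(E_2,c_2) \sum_{\rho_1} \langle\rho_1,c_1\rangle. \]
The last sum does not involve $\psi$, and we again conclude by induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lift}]
By Lemma \ref{sums} with $c = 0$, the maps $\psi$ and $\psi'$ have equally
many lifts to any cover $E$. The image of a lift which is not surjective is a
cover with smaller kernel. Sorting lifts by their images, we see by induction
that $\psi$ and $\psi'$ also have equally many surjective lifts to $E$.

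For an open normal subgroup $U$ of $G$, set $E_U = G/(U \cap \ker\psi)$. As
$\ker\psi$ is contained in wild inertia, $\psi$ makes $E_U$ a cover. The
projection $G \to E_U$ is a surjective lift of $\psi$, so $\psi'$ also has a
surjective lift to $E_U$. As $U$ varies, these lifts of $\psi'$ form an
inverse system of nonempty finite sets. An element of the inverse limit is a
surjection $\alpha \colon G \to G$ with $\psi\circ\alpha = \psi'$. A
surjective endomorphism of a finitely generated profinite group is an
automorphism, which finishes the proof.
\end{proof}

We return to the notation of Section \ref{constr}.

\begin{proof}[Proof of Theorem \ref{main}]
Let $\Gamma \cong \Z_p$ be the Galois group of the maximal unramified pro-$p$
extension of $K$. It is a quotient of $P$. As $[L:K]$ is prime to $p$, it is
also a quotient of the tame Galois group $T$ of $L$, and the kernel $T'$ has
order prime to $p$. Set $Q = P \times_\Gamma T$. For $\lambda \in \Lambda$,
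consider
\[ \psi_\lambda = (\lambda_*,\tau) \colon G_L \to Q. \]
By Proposition \ref{full}, the image of $\psi_\lambda$ surjects onto
$P = Q/T'$, so its index is prime to $p$. It also surjects onto $T$, and the
kernel of $Q \to T$ is pro-$p$. Hence $\psi_\lambda$ is surjective.

The projection to $T$ and the action of $P$ on $\mu$ define a homomorphism
$Q \to T \times \Aut(\mu)$ whose composite with each $\psi_\lambda$ is
$(\tau,\chi)$. Since $T'$ has order prime to $p$, inflation
$H^2(P,\mu) \to H^2(Q,\mu)$ is an isomorphism. So by Proposition \ref{full},
any two of the $\psi_\lambda$ satisfy the hypotheses of Theorem \ref{lift}.
For $\lambda,\lambda' \in \Lambda$, we therefore have
$\lambda'_* = \lambda_*\circ\alpha$ for some $\alpha \in \Aut(G_L)$.

The outer action of $G_L$ on $\Delta$ attached to $X_\lambda$ is
$\omega\circ\lambda_*$, where we view $\omega$ as a map on $P$ by Lemma
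\ref{monod}. As $\Delta$ has trivial center, this action determines the
extension:
\[ \Pi_{X_\lambda} \cong \{(a,\sigma) \in \Aut(\Delta) \times G_L \mid
   a \text{ maps to } \omega(\lambda_*\sigma) \text{ in } \Out(\Delta)\}. \]
Thus $(a,\sigma) \mapsto (a,\alpha(\sigma))$ is an isomorphism
$\Pi_{X_{\lambda'}} \to \Pi_{X_\lambda}$.

Take $X = X_\lambda$ with $\lambda \in \Lambda_{b-1}$ and
$X' = X_{\lambda'}$ with $\lambda' \in \Lambda_1$. We have proven (a), and
Proposition \ref{red} gives (b) and (c). In particular, the map from $B$ to
the coarse moduli space of curves of genus $g$ is nonconstant, and so has
finite fibers. As $\Lambda_1$ and $\Lambda_{b-1}$ are uncountable, the last
statement of the theorem follows.
\end{proof}

\section{The reduction of the Jacobian}

The Newton polygons of the curves in Proposition \ref{red} are classical. Let
$\F$ be a finite field of characteristic $p$, and let $e$ divide $\#\F-1$. By
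Davenport and Hasse \cite{dh}, the eigenvalues of Frobenius for the curve
$z^p-z = w^e$ over $\F$ are, up to sign, the Gauss sums
\[ \sum_{x \in \F^\times} \nu(x)\zeta^{\Tr_{\F/\F_p}(x)}. \]
Here $\zeta$ runs over the primitive $p$th roots of unity and $\nu$ over the
nontrivial characters of $\F^\times$ with $\nu^e = 1$.

\begin{proof}[Proof of Theorem \ref{newton}]
The integer $m = p^r-1$ has the form $kq-1$ with $k \ge 2$. Take $X$ and $X'$
as in the proof of Theorem \ref{main}. The reduction of $X$ over $\bar\F_p$ is
$z^p-z = w^m$. Take $\F = \F_{p^r}$, and let $\nu$ be the inverse of the
Teichm\"uller character. By Stickelberger's theorem \cite[\S6.2]{wash}, the
Gauss sum has valuation $v(p)/(p-1)$. This gives the slope $1/(r(p-1))$.

On the other hand, the square of a quadratic Gauss sum is $\pm\#\F$, so
$z^p-z = w^2$ is supersingular for odd $p$. The elliptic curve $z^2-z = w^3$
is supersingular in characteristic $2$. By Proposition \ref{red}, the Jacobian
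of $X'$ has potentially good supersingular reduction.
\end{proof}

The reductions of all of our curves have $p$-rank $0$, while Hoshi's criterion
concerns $p$-rank $g$. We do not know whether $\Pi_X$ detects good reduction
for the $p$-ranks in between, or in the genera not covered by Theorem
\ref{main}.

We end with the smallest case for $p = 5$. In Lemma \ref{adm}, we may take
$m = 3$ and $c = 1$, so that $f = 1-t^3$. The family is then
\[ y^5 = \frac{(1-t^3)(1-\lambda^3)}{(1-\lambda t)^3}, \]
of genus $4$. Take $d = 7$ and $K = \Q_5(\mu_{105},\varpi)$ with
$\varpi^6 = \zeta_5-1$, so that $b = 30$. Let $u \in K$ be a root of unity of
order $5^6-1$, and let $L$ be the unramified extension of $K$ of degree $7$.
Let $\lambda, \lambda' \in L$ satisfy
\[ \lambda^7 = u\varpi^{203}(1-\lambda^3), \qquad
   \lambda'^7 = u\varpi^{7}(1-\lambda'^3). \]
Then $X_\lambda$ has good reduction, and the stable reduction of
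$X_{\lambda'}$ consists of two curves of genus $2$ meeting in a point. Their
geometrically pro-$5$ fundamental groups are isomorphic.

\end{document}
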